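\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\m}{\mathfrak m}
\newcommand{\Sy}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{The sharp localization threshold for the Euler--Coriolis system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study perturbations of rigid rotation in the 3D Euler equations, with data in $H^s\cap L^2(\la x\ra^{2\sigma}dx)$. For every $s>45/2$ we determine exactly which weights give stability. If $\frac7{2s}+\frac1\sigma<1$, small data lead to global solutions that decay like $t^{-1}$ and scatter. If $\frac7{2s}+\frac1\sigma\ge1$, arbitrarily small Schwartz data lead to solutions that become arbitrarily large in $C^{1,\alpha}$. The first result removes all vector field hypotheses from the theorem of Ren and Tian. The second holds for every $s$.
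\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the Euler--Coriolis system on $\R^3$,
\begin{equation}\label{EC}
\partial_tu+u\cdot\nabla u+e_3\times u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
In an inertial frame, its solutions are the perturbations of the rigid rotation $\frac12e_3\times x$ in the Euler equations. The linearized system is dispersive, with dispersion relation $\Lambda(\xi)=\xi\cdot e_3/|\xi|$ and decay rate $t^{-1}$.

Guo, Pausader and Widmayer \cite{GPW} used this decay to construct global axisymmetric solutions. Ren and Tian \cite{RT} removed the symmetry. They proved global existence, $t^{-1}$ decay and scattering in $L^2$ when
\begin{equation}\label{RTnorm}
\|u_0\|_{H^{M_1}}+\sum_{a+b\le M_2}\|S^a\bar\Omega^bu_0\|_{L^2}+\||x|^{1+\beta_0}u_0\|_{L^2}
\end{equation}
is small. Here $S=x\cdot\nabla$, $\bar\Omega$ is the Lie derivative along $e_3\times x$, and their proof allows $M_1=M_2=10^6$, $\beta_0=10^{-2}$. To our knowledge this is the best result available without symmetry. We show that the vector fields are not needed, and we find the exact trade-off between the other two terms. Put
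\[
\|u\|_{s,\sigma}=\|u\|_{H^s}+\|\la x\ra^\sigma u\|_{L^2}.
\]

\begin{theorem}[Stability]\label{thm:stab}
Let $s>45/2$ and $\sigma>0$ satisfy $\frac7{2s}+\frac1\sigma<1$. There are $\eps_0,C>0$ such that, for divergence free $u_0$ with $\|u_0\|_{s,\sigma}\le\eps\le\eps_0$, the system \eqref{EC} has a unique solution $u\in C([0,\infty);H^s)$, and
\[
\|u(t)\|_{W^{1,\infty}}\le C\eps\la t\ra^{-1},\qquad \|u(t)\|_{H^{s-1}}\le C\eps,\qquad \|u(t)\|_{H^s}\le C\eps\la t\ra^{C\eps}.
\]
There is a solution $u_{\rm lin}$ of the linearized system such that $u-u_{\rm lin}\to0$ in $H^{s-1}$ as $t\to\infty$, and $\|u(t)-u_{\rm lin}(t)\|_{L^2}\le C\eps^2t^{-1/8}$ for $t\ge1$.
\end{theorem}

\begin{theorem}[Instability]\label{thm:inst}
Let $s,\sigma>0$ satisfy $\frac7{2s}+\frac1\sigma\ge1$. For all $\eps>0$, $\alpha\in(0,1)$ and $m\in\mathbb N$ there is a divergence free Schwartz field $u_0$ with
\[
\|u_0\|_{s,\sigma}+\sum_{a+b\le m}\|S^a\bar\Omega^bu_0\|_{L^2}\le\eps
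\]
whose maximal smooth solution satisfies $\sup_{0\le t<T^*}\|\nabla u(t)\|_{C^\alpha}\ge1/\eps$.
\end{theorem}

Since $H^3\subset C^{1,1/2}$, the two theorems combine as follows.

\begin{corollary}
Let $s>45/2$. The zero solution of \eqref{EC} is Lyapunov stable, with data measured by $\|\cdot\|_{s,\sigma}$ and solutions measured in $H^3$, if and only if $\sigma>\frac{2s}{2s-7}$.
\end{corollary}

We add some remarks on these results.
\begin{enumerate}
\item In \eqref{RTnorm} one can now take $M_2=0$ and any $\beta_0>0$, provided $M_1>\max\{\frac{45}2,\frac72(1+\beta_0^{-1})\}$. For example, smallness of $\|u_0\|_{23,6/5}$ suffices. With $\beta_0=0$, stability in $C^{1,\alpha}$ fails whatever $M_1$ and $M_2$ are.

\item Two questions remain open. Theorem \ref{thm:inst} shows that $s>7/2$ is necessary, but we do not prove stability for $7/2<s\le45/2$, where we expect the same threshold. The number $45/2$ comes from the exponent $1/8$ in Lemma \ref{lem:max}. Also, Theorem \ref{thm:inst} gives norm inflation and does not decide whether blow-up occurs.

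\item After rescaling, Theorem \ref{thm:stab} gives a global solution for any datum with finite norm once the rotation is fast enough. For Sobolev data without weights, fast rotation extends the lifespan \cite{Dut,KLT}; see also \cite{GHPW} for long lifespans in the axisymmetric case. The linear stability of other columnar vortices is studied in \cite{MRZ}. Ill-posedness of \eqref{EC} in certain Besov spaces is proved in \cite{LY}. Theorem \ref{thm:inst} is of a different nature, since it holds in arbitrarily high Sobolev spaces.

\item The mechanism behind Theorem \ref{thm:inst} is the precessional instability of Mahalov \cite{Mah} and Kerswell \cite{Ker}. We use the short wave analysis of \cite{CC,FV,LH}, and high order approximate solutions as in Grenier \cite{Gre}. Growth of a localized oscillation on a slower flow is also used in recent blow-up constructions such as \cite{ABC}. The point here is to produce the unstable flow from small data, exactly at the threshold.
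\end{enumerate}

The proofs rest on four ideas.
\begin{itemize}
\item \emph{A scale invariant measure of localization.} We bound the mass of the profile at frequency $N$ and distance $R/N$ by $R^{-\gamma}$, with $\gamma>1$. For $t\ll R$ this follows from a local energy estimate. For later times it suffices to bound the increments of the profile in $L^2$, without any weight.

\item \emph{Exact null identities.} Ren and Tian found that the symmetrized nonlinearity vanishes when the inputs have the same helicity and wavelength; a related cancellation appears in \cite{PW}. We write this factor explicitly in terms of the phase and the difference of the group velocities. The method of space-time resonances \cite{Sha,GMS} then needs at most two integrations by parts, and no vector fields.

\item \emph{Mixed norms.} We pair a two-dimensional dispersive estimate with a maximal estimate in the remaining direction. The latter uses that a linear wave has its frequencies locally near a circle, an effect also exploited in \cite[Section 7.4]{RT}.

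\item \emph{Parametric resonance.} On the critical curve, small data can create an oscillating shear of size $A/t$ at the origin, with $A$ arbitrarily large. It amplifies short waves with $\Lambda=1/2$ by the factor $t^{3\sqrt3A/16}$.
\end{itemize}

\subsection{Organization of the article}
Section \ref{sec:over} reduces Theorem \ref{thm:stab} to three estimates. Section \ref{sec:struct} contains the local energy estimate and the null identities, and Section \ref{sec:lin} the linear estimates. Sections \ref{sec:dt} and \ref{sec:int} bound the time derivative and the increments of the profile. Section \ref{sec:inst} proves Theorem \ref{thm:inst}.

\section{Overview of the proof}\label{sec:over}

\paragraph{Notation.} We write $\|\cdot\|$ for the $L^2$ norm, and $\xi=(\xi_h,\xi_z)$ for the horizontal and vertical parts of a vector. The Leray projector is $\PP$. In Sections \ref{sec:over}--\ref{sec:int}, $N$ and $R$ are dyadic numbers and $R\ge1$. The Littlewood--Paley projection $P_N$ has its symbol supported in $N/2\le|\xi|\le2N$. The projection $\tilde P_N$ has its symbol supported in $N/3\le|\xi|\le3N$, and $\tilde P_NP_N=P_N$. We put $u_N=P_Nu$.

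\paragraph{Important constants.} In Theorem \ref{thm:stab} we may decrease $\sigma$ and assume $\sigma<3/2$. The hypotheses allow us to fix $\gamma$ with
\begin{equation}\label{gamma}
\max\Big\{\frac89,\ \frac1s+\frac1\sigma\Big\}<\frac1\gamma<1-\frac5{2s}.
\end{equation}
In particular $1<\gamma<9/8$. We also fix a small absolute constant $\theta_*>0$, and then a constant $K_0\gg\theta_*^{-2}$.

\subsection{The dispersive unknowns}
As in \cite{LLZ,RT}, let $\PP_\mu=\frac12(\PP+\mu|D|^{-1}\curl)$ for $\mu=\pm1$. On divergence free fields,
\[
\mathcal L:=-\PP(e_3\times\cdot\,)=\sum_\mu i\mu\Lambda(D)\PP_\mu,\qquad U(t):=e^{t\mathcal L}=\sum_\mu e^{i\mu t\Lambda(D)}\PP_\mu .
\]
The profile $f=U(-t)u$ satisfies
\begin{equation}\label{feq}
\partial_tf=U(-t)\PP(u\times\curl u)=-U(-t)\PP\operatorname{div}(u\otimes u).
\end{equation}

We use the classical local theory \cite{KP}, which is unaffected by the skew-adjoint Coriolis term. For $s>5/2$ there is a unique maximal solution in $C([0,T^*);H^s)$. It conserves $\|u\|$ and satisfies
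\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\le\|u_0\|_{H^s}\exp\Big(C\int_0^t\|\nabla u\|_{L^\infty}dt'\Big).
\end{equation}
If $T^*<\infty$, the integral diverges at $T^*$.

Since $\sigma<3/2$, the weight $\la x\ra^{2\sigma}$ is in $A_2$, so $\PP$ is bounded on the weighted space \cite{Gra}. For given $\nabla u\in C_tL^\infty$, the equation $\partial_tu=-\PP(e_3\times u+u\cdot\nabla u)$ is a linear ODE for $u$, both in that space and in $L^2$. Hence $u$ and $f$ are continuous in time for the norm $\|\cdot\|_{s,\sigma}$.

\subsection{Localizations and norms}
Let $1=\sum_{R\ge1}\chi_R$ be a dyadic partition of unity. Here $\chi_1$ is supported in $|x|\le2$, and $\chi_R$ in $R/2\le|x|\le2R$ for $R\ge2$. Define
\begin{gather*}
a_{N,R}(g)=\|\chi_R(Nx)P_Ng\|,\qquad W(g)=\sup_{N,R}R^\gamma a_{N,R}(g),\\
z_N(g)=\sum_RR\,a_{N,R}(g),\qquad Z(g)=\sum_N(N+N^{5/2})z_N(g).
\end{gather*}
When the argument is omitted, it is $f(t)$.

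\begin{lemma}\label{lem:emb}
We have $W(g)\lesssim\|g\|_{s,\sigma}$. There are $\vartheta\in(0,1)$ and $s'<s$ such that $Z(g)\lesssim W(g)^\vartheta\|g\|_{H^{s'}}^{1-\vartheta}$.
\end{lemma}
\begin{proof}
The operator $P_N$ is bounded on $L^2(\la\min(1,N)x\ra^{2\sigma}dx)$, uniformly in $N$. So
\[
a_{N,R}(g)\lesssim\min\{\la N\ra^{-s},\la N\ra^\sigma R^{-\sigma}\}\|g\|_{s,\sigma}\le\la N\ra^{\gamma-s(1-\gamma/\sigma)}R^{-\gamma}\|g\|_{s,\sigma}.
\]
The exponent of $\la N\ra$ is negative by \eqref{gamma}. Next choose $\vartheta$ and $s'<s$ with $1/\gamma<\vartheta<1-5/(2s')$, and sum the bound $a_{N,R}\lesssim(R^{-\gamma}W)^\vartheta(\la N\ra^{-s'}\|g\|_{H^{s'}})^{1-\vartheta}$.
\end{proof}

Call $\xi$ \emph{polar} if $|\xi_h|\le2\theta_*|\xi|$ and \emph{non-polar} if $|\xi_h|\ge\theta_*|\xi|$. The same words apply to functions with such Fourier support. Fix a subordinate smooth $0$-homogeneous partition $1=\sum_\iota\chi^\iota$.

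An \emph{$(N,R)$-function} is a function $g$ with Fourier support in $N/3\le|\xi|\le3N$, measured by the norms $[g]_k=\|\la Nx/R\ra^kg\|$. We decompose
\begin{equation}\label{atoms}
f_N^{\mu,\iota}:=\PP_\mu\chi^\iota(D)P_Nf=\sum_Rf^{\mu,\iota}_{N,R},\qquad f^{\mu,\iota}_{N,R}=\PP_\mu\chi^\iota(D)\tilde P_N\big(\chi_R(N\cdot)P_Nf\big).
\end{equation}
The summands are $(N,R)$-functions with $[f^{\mu,\iota}_{N,R}]_4\lesssim a_{N,R}$.

\subsection{The bootstrap argument}
In Sections \ref{sec:over}--\ref{sec:int} we assume, on a time interval $[0,T]$, that
\begin{equation}\label{BA}
\|u_0\|_{s,\sigma}\le\eps,\qquad Z(f(t))\le\eps_1,\qquad \eps\le\eps_1\le\eps^{1/2}\ll1 .
\end{equation}

\begin{proposition}\label{prop:BA}
Under \eqref{BA}, we have $\|u(t)\|_{H^s}+W(t)\lesssim\eps\la t\ra^{C\eps_1}$ and $Z(t)+\|u(t)\|_{H^{s-1}}\lesssim\eps$ on $[0,T]$.
\end{proposition}
\begin{proof}
We use three estimates proved below. First, Lemmas \ref{lem:disp} and \ref{lem:dt} give
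\begin{equation}\label{A}
\|u(t)\|_{W^{1,\infty}}\lesssim\eps_1\la t\ra^{-1},\qquad \sum_N\la N\ra\|P_N\partial_tf\|\lesssim\eps_1^2t^{-9/8}\quad(t\ge1).
\end{equation}
Second, Lemma \ref{lem:far} gives constants $c_0,C_1$ such that, for $R\ge N$ and $t\le c_0R$,
\begin{equation}\label{B}
R^\gamma a_{N,R}(t)\le C_1\eps+C_1\int_0^t\big(R^{-1}+\eps_1\la t'\ra^{-1}\big)W(t')\,dt' .
\end{equation}
Third, Proposition \ref{prop:inc} gives, for $1\le t_1\le t_2$,
\begin{equation}\label{C}
\|P_N(f(t_2)-f(t_1))\|\lesssim t_1^{-\gamma}\Big(\eps_1^2+\eps_1\sup_{[t_1,t_2]}W\Big).
\end{equation}

The $H^s$ bound follows from \eqref{Hs} and \eqref{A}. Fix $c\le c_0$ with $C_1c\le1/4$, and let $W^*(t)=\sup_{[0,t]}W$, which is finite. If $R\le\max(N,1/c)$, then $R^\gamma a_{N,R}\lesssim\|u\|_{H^2}$. Otherwise we use \eqref{B} up to time $\min(t,cR)$, and \eqref{C} from time $cR$ on. Taking the supremum over $N$ and $R$ gives
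\[
W^*(t)\le C\eps\la t\ra^{C\eps_1}+\Big(\frac14+C\eps_1\Big)W^*(t)+C\eps_1\int_0^t\frac{W^*(t')}{\la t'\ra}\,dt' .
\]
Gronwall's inequality yields the bound for $W$.

Now let $g=f(t_2)-f(t_1)$ with $1\le t_1\le t_2\le2t_1$. Then $\|g\|\lesssim\eps t_1^{-1/8}$ by \eqref{A}, while $\|g\|_{H^s}+W(g)\lesssim\eps t_1^{C\eps_1}$. By Lemma \ref{lem:emb} and interpolation,
\begin{equation}\label{cauchy}
Z(g)+\|g\|_{H^{s-1}}\lesssim\eps t_1^{-c'}
\end{equation}
for some $c'>0$, once $\eps_1$ is small. We sum over dyadic time intervals, and use Lemma \ref{lem:emb} directly for $t\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Take $\eps_1=C_*\eps$ with $C_*$ large. By Lemma \ref{lem:emb}, $Z(f(t))$ is continuous and $Z(f(0))\lesssim\eps$. Proposition \ref{prop:BA} and a continuity argument give \eqref{BA} on $[0,T^*)$. Then $T^*=\infty$ by \eqref{A}. By \eqref{cauchy}, $f(t)$ has a limit $f_\infty$ in $H^{s-1}$, and we set $u_{\rm lin}=U(t)f_\infty$. The rate in $L^2$ follows from \eqref{A}.
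\end{proof}

\section{Structure of the nonlinearity}\label{sec:struct}

\subsection{A local energy estimate}
\begin{lemma}\label{lem:far}
The estimate \eqref{B} holds with $c_0=10^{-4}$.
\end{lemma}
\begin{proof}
We may assume $R\ge2$. Let $\phi_N(x)=N^3\la Nx\ra^{-20}$. Suppose $|t|\le\rho/12$. By nonstationary phase, the kernel of $U(t)\tilde P_N$ is $O(\phi_N)$ on $N|x|\ge\rho/2$. Hence
\begin{equation}\label{speed}
\|\one_{N|x|\ge\rho}U(t)P_Ng\|\lesssim\|\one_{N|x|\ge\rho/2}P_Ng\|+\rho^{-10}\|P_Ng\| .
\end{equation}
Let $u^\sharp=\sum_{N'\ge N/8}u_{N'}$ and $u^\flat=u-u^\sharp$. For $t\le c_0R$ and $N'\ge N/8$, \eqref{speed} gives $\|\one_{N|x|\ge R/16}u_{N'}\|\lesssim(RN'/N)^{-\gamma}W$. Summing in $N'$, we find
\begin{equation}\label{tail}
\big\|\one_{N|x|\ge R/8}\big(|u_N|+\phi_N*|u_N|+\phi_N*|u^\sharp|\big)\big\|\lesssim R^{-\gamma}W+R^{-10}\eps .
\end{equation}
Since $P_N(u^\flat\cdot\nabla u^\flat)=0$, we have
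\[
\partial_tu_N+u\cdot\nabla u_N=\mathcal Lu_N-[P_N\PP,u\cdot\nabla]u^\sharp-P_N\PP(u^\sharp\cdot\nabla u^\flat).
\]
Let $k$ be the kernel of $P_N\PP$. The commutator equals
\[
\int\big((u(y)-u(x))\cdot\nabla k(x-y)\big)u^\sharp(y)\,dy.
\]
So the last two terms are bounded pointwise by $C\|\nabla u\|_{L^\infty}\,\phi_N*|u^\sharp|$.

Let $\zeta$ be a smooth cutoff with $\zeta=0$ for $N|x|\le R/8$, $\zeta=1$ for $N|x|\ge R/4$, and $|\nabla\zeta|\lesssim N/R\le1$. We test the equation with $\zeta^2u_N$. The transport term contributes $\int\zeta(u\cdot\nabla\zeta)|u_N|^2$. Since $\mathcal L\tilde P_N$ is skew-adjoint, the linear term contributes $\la[\zeta,\mathcal L\tilde P_N]u_N,\zeta u_N\ra$. This commutator is bounded pointwise by $CR^{-1}\phi_N*|u_N|$. By \eqref{tail},
\[
\frac d{dt}\|\zeta u_N\|\lesssim\big(R^{-1}+\|u\|_{W^{1,\infty}}\big)\big(R^{-\gamma}W+R^{-10}\eps\big).
\]
Initially $\|\zeta u_N\|\lesssim R^{-\gamma}\eps$. Applying \eqref{speed} to $U(-t)$ gives $a_{N,R}\lesssim\|\zeta u_N\|+R^{-10}\eps$. We conclude by the first bound in \eqref{A}.
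\end{proof}

\subsection{Null identities}
Let $\xi_0=\xi_1+\xi_2$, and fix signs $\mu_0,\mu_1,\mu_2$. Put
\[
\kappa_j=\mu_j|\xi_j|,\quad\Lambda_j=\mu_j\Lambda(\xi_j),\quad v_j=\mu_j\nabla\Lambda(\xi_j),\quad\Phi=\Lambda_1+\Lambda_2-\Lambda_0 .
\]
For a symbol $m$ with values in the bilinear maps on $\mathbb C^3$, define $Q[m]$ by
\[
\widehat{Q[m](g_1,g_2)}(\xi_0)=\int e^{it\Phi}m\big(\hat g_1(\xi_1),\hat g_2(\xi_0-\xi_1)\big)\,d\xi_1 .
\]
Symmetrizing \eqref{feq} shows that $\partial_tf$ is the sum, over all signs, of the terms $Q[\m](\PP_{\mu_1}f,\PP_{\mu_2}f)$, where
\[
\m(h_1,h_2)=\frac{\kappa_2-\kappa_1}{2(2\pi)^3}\,\PP_{\mu_0}(\xi_0)\big(\PP_{\mu_1}(\xi_1)h_1\times\PP_{\mu_2}(\xi_2)h_2\big).
\]
By symmetry, we only consider input frequencies $N_1\ge N_2$. Let $\Sy$ be the class of symbols of the form
\[
\tilde m\big(\xi_1/N_1,\ \xi_2/N_2,\ \xi_0/|\xi_0|,\ |\xi_0|/N_1\big),
\]
where $\tilde m$ is smooth and compactly supported, with bounds independent of $N_1,N_2$. Identities between symbols are only needed on the Fourier supports of the inputs, and we extend symbols by cutoffs. Thus $\m\in N_1\Sy$.

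\begin{lemma}\label{lem:null}
Suppose that each input is polar or non-polar. Then one of the following cases applies, with $a,b,b'$ denoting symbols in $\Sy$.
\begin{enumerate}
\item[(a)] $N_1<K_0N_2$ and some input is non-polar. Then $\m=N_1^2\,a\cdot(v_1-v_2)$.
\item[(b)] $N_1<K_0N_2$ and both inputs are polar. Then
\[\m=N_1b\,\Phi+N_1^3b'\,(v_1+v_2)\cdot(v_1-v_2).\]
\item[(c)] $N_1\ge K_0N_2$ and $\xi_2$ is non-polar. Then $1=N_2\,a\cdot(v_1-v_2)$.
\item[(d)] $N_1\ge K_0N_2$, $\xi_2$ is polar, $\xi_1$ is non-polar, and $\mu_0=-\mu_1$. Then $\m\in N_2\Sy$ and $1=N_1\,a\cdot(v_1-v_2)$.
\item[(e)] $N_1\ge K_0N_2$, $\xi_2$ is polar, and either $\xi_1$ is polar or $\mu_0=\mu_1$. Then $\m=N_1b\,\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
From $\nabla\Lambda=|\xi|^{-3}(-\xi_z\xi_h,|\xi_h|^2)$ we get
\[
\kappa_j|v_j|^2=v_j\cdot e_3,\qquad\kappa_j^2|v_j|^2=1-\Lambda_j^2 .
\]
The first relation gives
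\begin{equation}\label{N1}
(\kappa_2-\kappa_1)|v_1|^2=\big(\kappa_2(v_1+v_2)-e_3\big)\cdot(v_1-v_2).
\end{equation}
For non-polar $\xi_1$ we have $|v_1|\sim1/N_1$. So \eqref{N1} and its symmetric version prove (a).

In case (b), $|\Lambda_1|$ and $|\Lambda_2|$ are close to $1$. Where $\Lambda_1\Lambda_2>0$, we have $|\Phi|\ge1/2$ and take $b'=0$. Suppose $\Lambda_1\Lambda_2<0$. Since $\kappa_0\Lambda_0=\kappa_1\Lambda_1+\kappa_2\Lambda_2$,
\begin{align*}
\kappa_0\Phi&=(\kappa_0-\kappa_1)(\Lambda_1+\Lambda_2)-(\kappa_2-\kappa_1)\Lambda_2,\\
\Lambda_1^2-\Lambda_2^2&=(\kappa_2^2-\kappa_1^2)|v_1|^2-\kappa_2^2(v_1+v_2)\cdot(v_1-v_2).
\end{align*}
With $q=(\kappa_0-\kappa_1)/(\Lambda_1-\Lambda_2)$, these combine to
\[
(\kappa_2-\kappa_1)\big[q(\kappa_1+\kappa_2)|v_1|^2-\Lambda_2\big]=\kappa_0\Phi+q\kappa_2^2(v_1+v_2)\cdot(v_1-v_2).
\]
Because $N_1\ge N_2$, the first term in the bracket is $O(\theta_*^2)$ with an absolute constant. So the bracket has modulus at least $1/2$, and (b) follows.

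In case (c), $|v_2\cdot e_3|\gtrsim\theta_*^2/N_2\gg|v_1|$. We take $N_2a=e_3/((v_1-v_2)\cdot e_3)$.

In case (d), the symbol $a$ comes from \eqref{N1}, since $|\kappa_2-\kappa_1|\sim N_1$. If $h$ spans the range of $\PP_{\mu_1}(\xi_1)$, then $\bar h$ spans that of $\PP_{-\mu_1}(\xi_1)$. As $(h\times h')\cdot h=0$, we get $\PP_{-\mu_1}(\xi_1)(h\times h')=0$ for every $h'$. So in $\m$ we may replace $\PP_{\mu_0}(\xi_0)$ by $\PP_{\mu_0}(\xi_1+\xi_2)-\PP_{\mu_0}(\xi_1)$, which lies in $(N_2/N_1)\Sy$.

In case (e), $\Lambda_0=\mu_0\mu_1\Lambda_1+O(1/K_0)$. Thus $\Phi$ is close to an odd integer, and $1/\Phi\in\Sy$.
\end{proof}

At fixed $\xi_0$ we have $\nabla_{\xi_1}\Phi=v_1-v_2$. Integration by parts gives
\begin{multline}\label{IBP}
Q[a\cdot(v_1-v_2)](g_1,g_2)=\frac itQ[(\nabla_{\xi_1}-\nabla_{\xi_2})\cdot a](g_1,g_2)\\
+\frac1t\sum_l\big(Q[a_l](x_lg_1,g_2)-Q[a_l](g_1,x_lg_2)\big).
\end{multline}
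Suppose that $g_j$ is an $(N_j,R_j)$-function. Then each use of \eqref{IBP} produces a factor $L/t$, where $L=\max_jR_j/N_j$. It consumes at most one power of the weight in $[g_j]_k$, and it does not enlarge the Fourier supports.

\section{Linear dispersion}\label{sec:lin}

For a unit vector $e$, write $x=y+re$ with $y\perp e$, and set
\[
\|G\|_{D_e}=\sup_y\|G\|_{L^2_r},\qquad\|F\|_{M_e}=\big\|\sup_r|F|\big\|_{L^2_y}.
\]
Then $\|FG\|\le\|F\|_{M_e}\|G\|_{D_e}$. If $\xi\cdot e$ ranges over a set of measure $\ell$ on the support of $\hat F$, Bernstein's inequality gives
\begin{equation}\label{bern}
\|F\|_{M_e}\lesssim\ell^{1/2}\|F\|,\qquad\|F\|_{L^\infty}\lesssim\ell^{1/2}\|F\|_{D_e}.
\end{equation}
In this section $g$ is an $(N,R)$-function and $t\ge1$. In the proofs we rescale to $N=1$ and treat $e^{it\Lambda}$; the other sign is the same.

\subsection{Dispersive estimates}
\begin{lemma}\label{lem:disp}
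There is a finite set $E$, consisting of $e_3$ and horizontal unit vectors, and a smooth $0$-homogeneous partition $1=\sum_{e\in E}\pi_e$, such that $\pi_{e_3}$ vanishes on non-polar frequencies and
\[
\|e^{\pm it\Lambda}\pi_e(D)g\|_{D_e}\lesssim NRt^{-1}[g]_2 .
\]
In particular $\|e^{\pm it\Lambda}g\|_{L^\infty}\lesssim N^{3/2}Rt^{-1}[g]_2$, and the first bound in \eqref{A} holds.
\end{lemma}
\begin{proof}
If $\xi_h\ne0$, let $e$ be horizontal and orthogonal to $\xi$. The Hessian of $\Lambda$ restricted to $e^\perp$ then has determinant $-|\xi_h|^2/|\xi|^6$. If $\xi_h=0$, let $e=e_3$; the determinant is $|\xi|^{-4}$. By compactness we can choose the partition so that the restricted Hessian is nondegenerate on the support of $\pi_e$.

For each fixed $\xi\cdot e$, stationary phase in $e^\perp$ bounds the two-dimensional kernel by $Ct^{-1}$, uniformly. By Plancherel in $r$ and Minkowski's inequality,
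\[
\|e^{it\Lambda}\pi_e(D)g\|_{D_e}\lesssim t^{-1}\|g\|_{L^1_yL^2_r}\lesssim t^{-1}R\,[g]_2 .
\]
The $L^\infty$ bound follows from \eqref{bern}. For \eqref{A}, we sum over the pieces \eqref{atoms}, and use Bernstein's inequality when $t\le1$.
\end{proof}

\subsection{Maximal estimates}
\begin{lemma}\label{lem:max}
Let $F=e^{\pm it\Lambda}g$, $e\in E$, and $\delta=\min\{1,\max(R/t,t^{-1/2})\}$. Then
\begin{align}
\|F\|_{M_e}&\lesssim N^{1/2}\delta^{1/4}[g]_2\qquad\text{if $e$ is horizontal},\label{M1}\\
\|N\nabla\Lambda(D)F\|_{M_e}&\lesssim N^{1/2}\delta^{1/4}[g]_2,\label{M2}\\
\|F\|_{M_e}&\lesssim N^{1/2}Rt^{-1/8}[g]_2.\label{M3}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{bern} we may assume that $\delta$ is small.

\emph{Step 1. Decomposition by group velocity.} Take $0\le\psi\in C_c^\infty(\R^3)$ with $\sum_{b\in\mathbb Z^3}\psi(\cdot-b)=1$. Put
\[
\psi_b=\psi(\delta^{-1}\nabla\Lambda-b),\qquad F_b=\psi_b(D)F,\qquad F_{b,\varrho}=\Big(\frac x{t\delta}+b\Big)^\varrho F_b\quad(|\varrho|\le2).
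\]
Then
\[
\widehat{F_{b,\varrho}}=e^{it\Lambda}\Big(\frac{i\nabla_\xi}{t\delta}-\frac{\nabla\Lambda}\delta+b\Big)^\varrho(\psi_b\hat g).
\]
We have $t\delta^2\ge1$ and $t\delta\ge R$, and the supports of the $\psi_b$ have bounded overlap. Hence $\sum_{b,\varrho}\|F_{b,\varrho}\|^2\lesssim[g]_2^2$. Also $\sum_b\la x/(t\delta)+b\ra^{-4}\lesssim1$. So by Cauchy--Schwarz, for any $I\subset\mathbb Z^3$,
\begin{equation}\label{orth}
\Big\|\sum_{b\in I}F_b\Big\|_{M_e}^2\lesssim\sum_{b\in I}\sum_{|\varrho|\le2}\|F_{b,\varrho}\|_{M_e}^2 .
\end{equation}

\emph{Step 2. The Fourier support of $F_{b,\varrho}$.} For $w=\nabla\Lambda(\xi)$ we have $|w|\sim|\xi_h|$, $w_z\sim|\xi_h|^2$, and
\[
|\xi_h|^2=w_z^4/|w|^6,\qquad|\xi_z|=w_z|w_h|/|w|^3 .
\]
Let $\theta_b=\delta|b|$, and suppose $F_b\neq0$. If $\theta_b\lesssim\delta^{1/2}$, then $|\xi_h|^2\lesssim\delta$ on the support. Otherwise $|w|\sim\theta_b$ and $|w_z|\lesssim\theta_b^2$ on the ball $|w-\delta b|\lesssim\delta$. There the two functions of $w$ above have Lipschitz constants $O(1)$ and $O(\theta_b^{-2})$. So in all cases, on the support,
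\begin{itemize}
\item $|\xi_h|^2$ lies in an interval of length $O(\delta)$;
\item $|\xi_z|$ lies in an interval of length $O(\min\{1,\delta/\theta_b^2\})$.
\end{itemize}

\emph{Step 3. Proof of \eqref{M1}.} Let $h$ be a function on $\R^2$ with Fourier support in $\{||\eta|^2-c|\le\delta\}$. We claim that
\[\|h\|_{L^2_{x_2}L^\infty_{x_1}}\lesssim\delta^{1/4}\|h\|.\]
For $c\le4\delta$ this is Bernstein's inequality. Otherwise we rescale to $c=1$, which replaces $\delta$ by $\delta/c$ and preserves the claim. By the asymptotics of the Bessel function $J_0$, a smooth radial cutoff to the annulus has a kernel $k$ with $|k(x)|\lesssim\delta\la x\ra^{-1/2}\la\delta x\ra^{-2}$. Thus $\|k\|_{L^1_{x_2}L^\infty_{x_1}}\lesssim\delta^{1/2}$, and the claim follows from Young's inequality and a $TT^*$ argument. We apply the claim to $F_{b,\varrho}$ at each height, and use \eqref{orth}.

\emph{Step 4. Proof of \eqref{M2} and \eqref{M3}.} For horizontal $e$, both follow from \eqref{M1}, since $\delta\le Rt^{-1/2}$. Let $e=e_3$.

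On the support of $\psi_b$, the symbol $\nabla\Lambda$ is $O(\theta_b+\delta)$. A derivative falling on it in Step 1 comes with the factor $(t\delta)^{-1}\le\delta$. So \eqref{M2} follows from \eqref{bern}, \eqref{orth} and
\[(\theta_b+\delta)\min\{1,\delta^{1/2}/\theta_b\}\lesssim\delta^{1/2}.\]

For \eqref{M3} we may assume $R\le t^{1/8}$, so that $\delta^{1/4}=t^{-1/8}$. The terms with $\theta_b\ge\delta^{1/4}$ contribute $O(\delta^{1/4}[g]_2)$, by \eqref{bern} and \eqref{orth}. The sum of the other terms has Fourier support in $|\xi_h|\lesssim\delta^{1/4}$. Its $L^2$ norm is therefore at most $C\delta^{1/4}\|g\|_{L^1_{x_h}L^2_{x_z}}\lesssim\delta^{1/4}R[g]_2$, and we use \eqref{bern} again.
\end{proof}

\section{Time decay of $\partial_tf$}\label{sec:dt}

\begin{lemma}\label{lem:prod}
Let $m\in\Sy$, $t\ge1$ and $\{i,j\}=\{1,2\}$. For $l=1,2$, let $g_l$ be an $(N_l,R_l)$-function with $[g_l]_2\le1$. Then $Q=Q[m](g_1,g_2)$ satisfies
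\begin{align}
\|Q\|&\lesssim N_2^{1/2}N_jR_jt^{-1},\label{P0}\\
\|Q\|&\lesssim N_i^{1/2}N_jR_1R_2t^{-9/8}.\label{P1}
\end{align}
Let $\delta_i$ be the number $\delta$ of Lemma \ref{lem:max} for $R=R_i$. If one input is non-polar, or if $m=N_iv_i\cdot a$ with $a\in\Sy$, then
\begin{equation}\label{P2}
\|Q\|\lesssim N_i^{1/2}N_jR_jt^{-1}\delta_i^{1/4}.
\end{equation}
Finally, without any weighted bound on $g_i$,
\begin{equation}\label{P3}
\|Q\|\lesssim N_j^{3/2}R_jt^{-1}\|g_i\| .
\end{equation}
\end{lemma}
\begin{proof}
Expand $\tilde m$ in a Fourier series in all its variables. Each term translates $g_l$ by some $y_l/N_l$, which costs at most $C\la y_l\ra^2$, and applies a unimodular multiplier to the output. The coefficients decay rapidly. So it suffices to bound $\|G_1G_2\|$, where $G_l=e^{i\mu_lt\Lambda}g_l$.

The $L^\infty$ bound of Lemma \ref{lem:disp} gives \eqref{P3}, and also \eqref{P0} for $j=2$. For the other estimates we use
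\[\|G_1G_2\|\le\sum_{e\in E}\|G_i\|_{M_e}\|\pi_e(D)G_j\|_{D_e}\]
and Lemma \ref{lem:disp}. Then \eqref{bern} gives \eqref{P0} for $j=1$, and \eqref{M3} gives \eqref{P1}.

For \eqref{P2}, if $g_j$ is non-polar then only horizontal $e$ occur, and we use \eqref{M1}. If $m=N_iv_i\cdot a$, we expand $a$ instead of $m$ and use \eqref{M2}. If $g_i$ is non-polar, then $m$ has this form with $a=mv_i/(N_i|v_i|^2)$.
\end{proof}

\begin{lemma}\label{lem:dt}
The second bound in \eqref{A} holds.
\end{lemma}
\begin{proof}
By \eqref{P1} and \eqref{atoms}, $\|u_{N_1}\otimes u_{N_2}\|\lesssim t^{-9/8}N_1^{1/2}z_{N_1}N_2z_{N_2}$. For $N_1\ge N_2$, this product only contributes to frequencies $N\lesssim N_1$. The divergence form of \eqref{feq} gives
\[
\sum_N\la N\ra\|P_N\partial_tf\|\lesssim t^{-9/8}\sum_{N_1,N_2}\la N_1\ra N_1^{3/2}z_{N_1}\,N_2z_{N_2}\lesssim t^{-9/8}Z^2 .\qedhere
\]
\end{proof}

\section{Frequency interactions}\label{sec:int}

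\begin{proposition}\label{prop:inc}
The estimate \eqref{C} holds.
\end{proposition}

We write $\partial_tf$ as a sum of terms $Q[\m](f_{N_1}^{\mu_1,\iota_1},f_{N_2}^{\mu_2,\iota_2})$ with $N_1\ge N_2$, and apply Lemma \ref{lem:null}. The symbols $N_1b\Phi$ are treated by a normal form. We show that all other terms together contribute $O(t^{-1-\gamma}ZW)$ to $\|P_N\partial_tf\|$. Integration in time then gives \eqref{C}.

\subsection{Normal form}
Integrating by parts in time,
\begin{multline*}
i\int_{t_1}^{t_2}Q[b\Phi](g_1,g_2)\,dt=Q[b](g_1,g_2)\Big|_{t_1}^{t_2}\\
-\int_{t_1}^{t_2}\big(Q[b](\partial_tg_1,g_2)+Q[b](g_1,\partial_tg_2)\big)dt,
\end{multline*}
where $g_l=f_{N_l}^{\mu_l,\iota_l}$. We multiply by $N_1$ and sum. By \eqref{P1}, the boundary terms are at most
\[Ct_1^{-9/8}\sum_{N_1,N_2} N_1^{3/2}z_{N_1}N_2z_{N_2}\lesssim t_1^{-9/8}\eps_1^2.\]
By \eqref{P3} and \eqref{A}, the integrands are at most
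\[
Ct^{-1}\sum_{N_1,N_2}\Big(N_1\|P_{N_1}\partial_tf\|\,N_2^{3/2}z_{N_2}+N_1^{5/2}z_{N_1}\|P_{N_2}\partial_tf\|\Big)\lesssim t^{-17/8}\eps_1^3 .
\]
Both contributions are acceptable, since $\gamma<9/8$.

\subsection{High-high interactions}
Consider case (a) and the second term in case (b). Decompose the inputs by \eqref{atoms}, and choose $\{i,j\}=\{1,2\}$ with $R_i\ge R_j$. We claim that each piece has $L^2$ norm at most
\begin{equation}\label{HH}
CN_1^{5/2}\,\frac{R_j}t\,\min\Big\{1,\frac{R_i}t\Big\}\,\delta_i^{1/4}\,a_{N_1,R_1}a_{N_2,R_2}.
\end{equation}
If $R_i\ge t$, this is \eqref{P0}. Let $R_i<t$, and note that $L\sim R_i/N_1$. In case (a), we use \eqref{IBP} once and then \eqref{P2}.

In case (b), we write $v_1+v_2=2v_i\pm(v_1-v_2)$ and use \eqref{IBP} once. There are three kinds of terms.
\begin{itemize}
\item If the factor $v_i$ remains, we use \eqref{P2}.
\item If a factor $v_1-v_2$ remains, we use \eqref{IBP} again and then \eqref{P0}. The extra gain is $R_i/t\le\delta_i^{1/4}$.
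\item If the derivative falls on one of these two factors, \eqref{IBP} gains $1/(N_1t)$ instead of $L/t$. Then \eqref{P1} gives \eqref{HH}, since $t^{-1/8}\le\delta_i^{1/4}$.
\end{itemize}

This proves the claim. Now $a_{N_i,R_i}\le R_i^{-\gamma}W$. Since $1<\gamma<9/8$,
\begin{multline*}
\sum_{R_i}R_i^{-\gamma}\min\Big\{1,\frac{R_i}t\Big\}\delta_i^{1/4}\\
\lesssim t^{-9/8}\sum_{R\le\sqrt t}R^{1-\gamma}+t^{-5/4}\sum_{R\le t}R^{5/4-\gamma}+\sum_{R>t}R^{-\gamma}\lesssim t^{-\gamma}.
\end{multline*}
Summing also in $R_j$ gives $Ct^{-1-\gamma}WN_1^{5/2}(z_{N_1}+z_{N_2})$. The sum over $N_1\sim N_2$ is $O(t^{-1-\gamma}ZW)$.

\subsection{High-low interactions}
In cases (c) and (d), we have $\m\in B\Sy$ and $1=A\,a\cdot(v_1-v_2)$. Here $(A,B)=(N_2,N_1)$ in case (c), and $(A,B)=(N_1,N_2)$ in case (d).

Decompose the inputs by \eqref{atoms}, and choose $\{i,j\}=\{1,2\}$ with $L=R_i/N_i$. If $AL<t$, we insert the identity for $1$ and apply \eqref{IBP}, twice in succession. By \eqref{P0}, each piece has norm at most
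\[
CB\min\Big\{1,\frac{AR_i}{N_it}\Big\}^2N_2^{1/2}N_j\frac{R_j}t\,a_{N_1,R_1}a_{N_2,R_2}.
\]
For every $\rho>0$ we have $\sum_RR^{-\gamma}\min\{1,R/\rho\}^2\lesssim\rho^{-\gamma}$. So the sum over $R_1,R_2$ is at most
\[Ct^{-1-\gamma}W\cdot BN_2^{1/2}N_j(A/N_i)^\gamma z_{N_j}.\]
The last factor is bounded as follows:
\[
\begin{array}{c|cc}
&i=1&i=2\\\hline
\text{(c)}&N_2^{5/2}z_{N_2}&(N_2/N_1)^{1/2}N_1^{5/2}z_{N_1}\\[2pt]
\text{(d)}&N_2^{5/2}z_{N_2}&(N_2/N_1)^{3/2-\gamma}N_1^{5/2}z_{N_1}
\end{array}
\]
Only $N_1\sim N$ contribute to $P_N\partial_tf$, and the sum of each entry over $N_2\le N_1$ is $O(Z)$. This proves Proposition \ref{prop:inc} and completes the proof of Theorem \ref{thm:stab}.\qed

\section{Instability on and below the critical curve}\label{sec:inst}

We now prove Theorem \ref{thm:inst}. Increasing $s$ and $\sigma$, we may assume $\frac7{2s}+\frac1\sigma=1$. Equivalently, $s>7/2$ and
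\begin{equation}\label{crit}
(s-\tfrac72)(\sigma-1)=\tfrac72 .
\end{equation}
If $u$ solves \eqref{EC}, so does $u^N(t,x)=N^{-1}u(t,Nx)$. For $N\ge1$, we have $\|\nabla u^N\|_{C^\alpha}\ge\|\nabla u\|_{C^\alpha}$. We construct $u$ at unit scale and check the smallness of $u^N(0)$.

Set $A=1000(s+m)/\alpha$ and $\nu=3\sqrt3/16$. We choose a profile $\Psi$, then a large integer $K$, and finally let a real parameter $R$ tend to infinity. Implicit constants may depend on $A,\Psi,K$, but not on $R$. Put
\begin{gather*}
N=R^{1/(s-5/2)},\qquad T=R^{21/10},\qquad\lambda=T^{6/\alpha},\\
\tau=R^2+t,\qquad G(t)=(\tau/R^2)^{\nu A}.
\end{gather*}
We identify horizontal vectors with complex numbers, so that $e_3\times$ acts as multiplication by $i$. The gradient of a field is the matrix $(\nabla u)_{ij}=\partial_ju_i$.

\subsection{The background data}
Take $0\le\Psi_*\in C_c^\infty(\R^2\times\R)$, supported in $1<|\zeta|<2$, even in $\zeta$, and radially nonincreasing in $\eta$. Normalize it by $2\pi\int\zeta^2\Psi_*(0,\zeta)\,d\zeta=A$. Define
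\[
\Psi(\eta,\zeta)=\frac1J\sum_{j=1}^J2^{-3j}\Psi_*\big(2^{j(s-7/2)}\eta,\,2^{-j}\zeta\big).
\]
Then $2\pi\int\zeta^2\Psi(0,\zeta)\,d\zeta=A$. By \eqref{crit}, each of the two terms in
\[
\mathfrak n(\Psi)=\big\||\zeta|^{s-1}\Psi\big\|+\big\||\zeta|^{-1}|D_\eta|^\sigma\Psi\big\|
\]
takes the same value on all the summands. The summands have disjoint supports in $\zeta$, so $\mathfrak n(\Psi)=J^{-1/2}\mathfrak n(\Psi_*)$. The background datum is
\[
\bar u_0(x)=-R^{-2}\,\PP\Big(e_2\iint\frac{\Psi(\eta,\zeta)}{i\zeta}e^{i(\eta\cdot x_h/R+\zeta x_z)}d\eta\,d\zeta\Big).
\]
It is real and odd. It has the form $R^{-2}V_R(x_h/R,x_z)$, where $V_R$ converges in Schwartz space as $R\to\infty$, the symbol of $\PP$ tending to the horizontal projection. By the choice of $N$ and by \eqref{crit},
\[N^{s-5/2}R^{-1}=N^{-5/2-\sigma}R^{\sigma-1}=1.\]
Therefore $\limsup_{R\to\infty}\|\bar u_0^N\|_{s,\sigma}\le C_{s,\sigma}\mathfrak n(\Psi)$. We fix $J$ so that this is less than $\eps/2$. The operators $S$ and $\bar\Omega$ commute with horizontal and vertical dilations. So $\|S^a\bar\Omega^b\bar u_0^N\|\lesssim N^{-5/2}R^{-1}\to0$.

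\subsection{The background flow}
Define $\bar u=\sum_{k=1}^K\bar u_k$, where
\[
\bar u_1=U(t)\bar u_0,\qquad\bar u_k=-\int_0^tU(t-t')\sum_{\substack{i+j=k\\ i,j\ge1}}\PP(\bar u_i\cdot\nabla\bar u_j)\,dt' .
\]
These fields are real, odd and divergence free. Their Fourier supports lie in a box $|\xi_h|\lesssim1/R$, $|\xi_z|\lesssim1$. Put
\[
H(t,x)=-iR^{-2}\iint\Psi(\eta,\zeta)\exp\Big(i\frac{\eta\cdot x_h}R+i\zeta x_z+\frac{it|\eta|^2}{2R^2\zeta^2}\Big)d\eta\,d\zeta ,
\]
and let $\beta(t)=e^{-it}H(t,0)$, $B_0=\beta\otimes e_3$ and $B=\nabla\bar u(t,0)$.

For $a\ge1$, uniformly in $y$,
\[
\int\Psi(\eta,\zeta)\,e^{iy\cdot\eta+ia|\eta|^2/2}d\eta=\frac{2\pi i}ae^{-i|y|^2/(2a)}\big(\Psi(-y/a,\zeta)+O(1/a)\big).
\]
Since $0\le\Psi(\eta,\zeta)\le\Psi(0,\zeta)$, it follows that
\begin{equation}\label{H}
|H(t,x)|\le\frac A\tau+O\Big(\frac{R^2}{\tau^2}\Big),\qquad H(t,0)=\frac A\tau+O\Big(\frac{R^2}{\tau^2}\Big).
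\end{equation}
Each time derivative brings a factor $|\eta|^2/R^2$ into the amplitude. So stationary phase also gives $\partial_t^kH(t,0)=O(\tau^{-1-k})$.

\begin{lemma}\label{lem:bg}
On $[0,T]$, the field $\bar u$ solves \eqref{EC} up to an error $O(R^{-K/2})$ in $L^2$. Moreover $\|\nabla^2\bar u\|_{L^\infty}\lesssim1$, and
\begin{equation}\label{bg}
\nabla\bar u=(e^{-it}H)\otimes e_3+O(R^{-3}),\qquad\Big|\int_0^t(B-B_0)\,dt'\Big|\lesssim R^{-23/10}.
\end{equation}
\end{lemma}
\begin{proof}
For $\xi',\xi''$ in the box, $|\xi'\times\xi''|\lesssim1/R$. So a divergence free field $v$ satisfies
\[|\hat v(\xi')\cdot\xi''|\lesssim|\hat v(\xi')|\min\{1,(R|\xi'|)^{-1}\}.\]
Integrating over the box gives
\[
\|\widehat{v\cdot\nabla v'}\|_{L^\infty}\lesssim R^{-3}\log R\,\|\hat v\|_{L^\infty}\|\hat v'\|_{L^\infty}.
\]
Since $TR^{-3}\log R\lesssim R^{-4/5}$, induction yields $\|\hat{\bar u}_k\|_{L^\infty}\lesssim R^{-4(k-1)/5}$. This proves the bound on the error, which consists of the products with $i+j>K$, and the bound on $\nabla^2\bar u$. It also gives $\|\hat{\bar u}_k\|_{L^1}\lesssim R^{-22/5}$ for $k\ge4$.

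For $\bar u_2$ we use the oscillation in time. Both inputs have $|\Lambda|=1+O(R^{-2})$. Therefore $|\Phi|\ge\min\{\frac12,|\Lambda(\xi)|-CR^{-2}\}$, where $\xi$ is the output frequency. For $|\xi_z|\ge R^{-2}$ this gives $|\Phi|\gtrsim\min\{1,R|\xi_z|\}$. So
\[
|\hat{\bar u}_2(\xi)|\lesssim R^{-3}\begin{cases}T,&|\xi_z|\le R^{-2},\\1+(R|\xi_z|)^{-1},&|\xi_z|\ge R^{-2}.\end{cases}
\]
Hence $\|\hat{\bar u}_2\|_{L^1}\lesssim R^{-49/10}$, and $\|\hat{\bar u}_3\|_{L^1}\lesssim T\|\hat{\bar u}_1\|_{L^1}\|\hat{\bar u}_2\|_{L^1}\lesssim R^{-24/5}$. Altogether $\|\nabla(\bar u-\bar u_1)\|_{L^\infty}\lesssim R^{-22/5}$, which is acceptable in both parts of \eqref{bg}.

It remains to treat $\bar u_1$. The symbol of $U(t)$ is $\cos(t\Lambda)-\sin(t\Lambda)\frac\xi{|\xi|}\times$. At $\xi=(\eta/R,\zeta)$ we have
\[
\operatorname{sgn}(\zeta)\frac\xi{|\xi|}=e_3+O(R^{-1}),\qquad|\Lambda|=1-\frac{|\eta|^2}{2R^2\zeta^2}+O(R^{-4}).
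\]
Horizontal derivatives gain a factor $1/R$, and $TR^{-4}\le R^{-1}$. Using that $\Psi$ is even, we obtain the first part of \eqref{bg}.

In this computation we compared exponentials $e^{\pm it\omega}$ with $\omega$ near $1$. Their amplitudes differ by $O(R^{-3})$ and their frequencies by $O(R^{-4})$. Integration in time only divides by $\pm i\omega$. So the primitives also differ by $O(R^{-3})$.
\end{proof}

\subsection{Parametric resonance}
Let $d(t)=-\int_t^\infty\beta\,dt'$. Two integrations by parts give $d=i\beta+O(\tau^{-2})$. The matrix $F_0=I+d\otimes e_3$ solves $\dot F_0=B_0F_0$, because $d$ is horizontal. Define $F$ by $\dot F=BF$ and $F(0)=F_0(0)$. The matrix $F_0^{-1}F$ solves a linear equation with coefficient
\[F_0^{-1}(B-B_0)F_0=B-B_0+O(R^{-5})=O(R^{-3}).\]
By \eqref{bg} and Gronwall's inequality,
\begin{equation}\label{F}
|F-F_0|\lesssim R^{-23/10}\quad\text{on }[0,T].
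\end{equation}

Consider the linearization of \eqref{EC} at the linear flow $Bx$:
\begin{equation}\label{kelvin}
\partial_tw+\PP(Bx\cdot\nabla w+Bw+e_3\times w)=0,\qquad\nabla\cdot w=0 .
\end{equation}
Let $\xi(t)=F(t)^{-\top}k$. Then $b=\hat w(t,\xi(t))$ is orthogonal to $\xi$, and $\dot b+Bb+e_3\times b$ is parallel to $\xi$. Write $b=pe_a+qe_b$, where
\[e_b=\frac{e_3\times\xi}{|e_3\times\xi|},\qquad e_a=e_b\times\frac\xi{|\xi|}.\]
The pair $(p,q)$ solves a linear ODE with a real $2\times2$ matrix $\mathcal M(B,\xi)$. This matrix is affine in $B$, and it is smooth and $0$-homogeneous in $\xi$ away from the vertical axis. Let $\Sigma(t,t';k)$ be the propagator of this ODE, and put $k_0=(\sqrt3/2,0,1/2)$.

\begin{lemma}\label{lem:PSI}
There is a unit vector $b_0\in\R^2$ such that, for $|k/|k|-k_0|\le T^{-3/2}$ and $0\le t'\le t\le T$,
\[
|\partial_k^\varrho\Sigma(t,t';k)|\lesssim_\varrho\Big(\frac T{|k|}\Big)^{|\varrho|}\frac{G(t)}{G(t')},\qquad|\Sigma(T,0;k)b_0|\gtrsim G(T).
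\]
\end{lemma}
\begin{proof}
By \eqref{bg} and \eqref{F}, the matrix $\mathcal M(B,F^{-\top}k)$ differs from $\mathcal M(B_0,F_0^{-\top}k_0)$ by $O(R^{-1/5})$ in $L^1(0,T)$. By Duhamel's formula, it suffices to prove the two bounds with $\varrho=0$ for the latter matrix. The bounds for $\varrho\ne0$ then follow by differentiating the equation, since $\partial_k^\varrho\mathcal M=O(|k|^{-|\varrho|})$.

The vector $F_0^{-\top}k_0=k_0-(d\cdot k_0)e_3$ has direction $(\sin\phi,0,\cos\phi)$, where $\cot\phi=3^{-1/2}-\operatorname{Re}d$. Thus $e_b=e_2$ and $e_a=(\cos\phi,0,-\sin\phi)$. Writing $\beta=\beta_1+i\beta_2$, the ODE reads
\[
\dot p=q\cos\phi+\beta_1p\sin\phi\cos\phi,\qquad\dot q=-p\cos\phi+\beta_2p\sin\phi .
\]
It suffices to study real solutions. Then $Y=e^{it/2}(p+iq)$ satisfies
\[
\dot Y=-i\big(\cos\phi-\tfrac12\big)Y+\frac{\sin\phi}4\big((1+\cos\phi)\beta-(1-\cos\phi)\bar\beta\big)\big(Y+e^{it}\bar Y\big).
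\]
We insert $\beta=e^{-it}H(t,0)$ and $d=i\beta+O(\tau^{-2})$, and expand around $\phi=\pi/3$. There $\frac14\sin\phi\,(1+\cos\phi)=\nu$. So
\[
\dot Y=\nu H(t,0)\bar Y+\sum_{n\in\{-1,1,2\}}e^{int}\mathcal H_n(t)Y+O(\tau^{-2}|Y|),
\]
where the real-linear maps $\mathcal H_n$ satisfy $\mathcal H_n=O(\tau^{-1})$ and $\dot{\mathcal H}_n=O(\tau^{-2})$. The substitution $\tilde Y=Y-\sum_n(in)^{-1}e^{int}\mathcal H_nY$ removes the oscillating terms. By \eqref{H},
\[
\frac{d\tilde Y}{dt}=\frac{\nu A}\tau\,\overline{\tilde Y}+O\big(R^2\tau^{-2}|\tilde Y|\big).
\]
Without the error term, the real and imaginary parts evolve like $G$ and $1/G$. The coefficient of the error has bounded integral, and the upper bound follows.

On $[C_0R^2,T]$ this integral is small if $C_0$ is large. So the solution with $\tilde Y(C_0R^2)=1$ satisfies $|\tilde Y(T)|\gtrsim G(T)$. On $[0,C_0R^2]$ the propagator and its inverse are bounded. This gives $b_0$.
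\end{proof}

\subsection{The unstable wave packet}
Since $\bar u$ is odd, the remainder $\rho=\bar u-Bx$ satisfies $|\rho|\lesssim|x|^2$ and $|\nabla\rho|\lesssim|x|$. Its Fourier support is bounded. The linearization at $\bar u$ is \eqref{kelvin} with the right-hand side
\[\mathcal Rw=-\PP(\rho\cdot\nabla w+w\cdot\nabla\rho).\]

Let $\|w\|_{(n)}=\|\la\lambda^{2/3}x\ra^nw\|$. For $0\le j\le K$, let $\mathcal W_j(t)$ be the class of complex divergence free Schwartz fields with Fourier support in
\[\{|F(t)^\top\xi-\lambda k_0|\le(j+1)\lambda^{2/3}\}.\]
The flow of \eqref{kelvin} preserves these classes. Since $\lambda^{1/3}\ge T^2$, Lemma \ref{lem:PSI} bounds this flow by $CG(t)/G(t')$ in every norm $\|\cdot\|_{(n)}$. The operator $\mathcal R$ maps $\mathcal W_j$ into $\mathcal W_{j+1}$, and
\[
\|\mathcal Rw\|_{(n)}\lesssim(\lambda\cdot\lambda^{-4/3}+\lambda^{-2/3})\|w\|_{(n+2)}\lesssim T^{-2}\|w\|_{(n+2)}.
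\]

Define $\mathfrak a$ by $\mathfrak aG(T)=\lambda^{-2}T^{-2}$. Let $w_0\in\mathcal W_0$ solve \eqref{kelvin} with the following initial data. The coordinates $(p,q)$ of $\hat w_0(0,F(0)^{-\top}k)$ are
\[\mathfrak a\lambda^{-1}\chi\big(\lambda^{-2/3}(k-\lambda k_0)\big)\,b_0,\]
where $\chi$ is a fixed bump function supported in the unit ball. For $1\le j\le K$, let $w_j$ solve \eqref{kelvin} with zero data and right-hand side $\mathcal Rw_{j-1}$. By induction, $\|w_j(t)\|_{(n)}\lesssim T^{-j}\mathfrak aG(t)$.

Put $w=\operatorname{Re}\sum_{j=0}^Kw_j$. It solves the linearization at $\bar u$ up to an error $O(T^{-K}\mathfrak aG(t))$ in $L^2$. Its Fourier support has measure $O(\lambda^2)$. By Lemma \ref{lem:PSI} and Bernstein's inequality,
\begin{equation}\label{w}
\|w(t)\|_{(2)}\lesssim\mathfrak aG(t),\qquad\|w(T)\|\gtrsim\mathfrak aG(T),\qquad\|\nabla w(t)\|_{L^\infty}\lesssim\lambda^2\mathfrak aG(t)\le T^{-2}.
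\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Let $u$ be the solution with the Schwartz datum $\bar u_0+w(0)$. We have $\mathfrak a\le R^{-\nu A/10}$ and $N\le\lambda$. So the norms of $w(0)^N$ that appear in the theorem are
\[O(\lambda^{2(s+m)}\mathfrak a)=O\big(R^{26(s+m)/\alpha-\nu A/10}\big).\]
This tends to $0$ by the choice of $A$. Hence $u^N(0)$ satisfies the smallness condition for large $R$.

If $T^*\le T$, then $\|\nabla u\|_{L^\infty}$ is unbounded and we are done. Otherwise, let $r=u-\bar u-w$, so that $r(0)=0$. The field $\bar u+w$ solves \eqref{EC} up to an error whose $L^2$ norm is at most
\[C\big(R^{-K/2}+T^{-K}\mathfrak aG(t)+\lambda^2\mathfrak a^2G(t)^2\big).\]
In the $L^2$ estimate for $r$, the growth rate is at most the operator norm of the symmetric part of $\nabla(\bar u+w)$. For a horizontal vector $\beta$, the symmetric part of $\beta\otimes e_3$ has norm $|\beta|/2$. By \eqref{H}, \eqref{bg} and \eqref{w}, the rate is therefore at most $A/(2\tau)$ plus a function with bounded integral on $[0,T]$.

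Since $\frac12<2\nu$, the amplification from time $t$ to time $T$ is $O(G(T)^2/G(t)^2)$. Thus
\[
\|r(T)\|\lesssim TG(T)^2\big(R^{-K/2}+T^{-K}\mathfrak a+\lambda^2\mathfrak a^2\big).
\]
The last term equals $T^{-1}\mathfrak aG(T)$. The quantities $T$, $G(T)$ and $\mathfrak a^{-1}$ are bounded by powers of $R$ that do not depend on $K$. So for $K$ large the other two terms are also $o(\mathfrak aG(T))$.

The fields $\bar u$ and $w$ have disjoint Fourier supports. By \eqref{w},
\[\la u(T),w(T)\ra\gtrsim(\mathfrak aG(T))^2.\]
On the other hand, $w$ has frequency $\sim\lambda$ and $\|w\|_{L^1}\lesssim\lambda^{-1}\|w\|_{(2)}$. Hence
\[
|\la u(T),w(T)\ra|\lesssim\lambda^{-2-\alpha}\|\nabla u(T)\|_{C^\alpha}\,\mathfrak aG(T).
\]
We conclude that $\|\nabla u^N(T)\|_{C^\alpha}\ge\|\nabla u(T)\|_{C^\alpha}\gtrsim\lambda^\alpha T^{-2}=T^4$. This exceeds $1/\eps$ for large $R$.
\end{proof}

\end{document}
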